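# The Bryuno interpolation for the standard map beyond boundedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho(\omega)$ be the radius of convergence of the Lindstedt series of the standard map and $B(\omega)$ the Bryuno function. Berretti and Gentile showed that $\log\rho+2B$ is bounded. We prove that the analogous quantity for the semistandard map extends to a continuous function $\Upsilon$, explicit at the rationals. For the standard map we prove that $0\le\Upsilon-\log\rho-2B\le Cq^{-1}\log^2(2q)$ for every denominator $q\le e^{cB(\omega)}$ of a convergent of $\omega$. The error term cannot be removed: $\log\rho+2B$ oscillates by at least $q^{-1}\log4$ at each rational $p/q$, so it has no continuous extension to any interval.

## 1. Introduction

We take up the problem, studied in [BG1, BG2], of how the radius of convergence of the Lindstedt series depends on the rotation number. Our subject is what remains after the singular part, described by the Bryuno function, has been subtracted.

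Consider the maps of the cylinder
$$x'=x+y+f(x),\qquad y'=y+f(x).$$
The *standard map* has $f(x)=\varepsilon\sin x$. The *semistandard map* [GP] keeps only the positive harmonic, $f(x)=\varepsilon e^{ix}/2i$. An invariant curve with irrational rotation number $\omega$ is given by $x=\alpha+u(\alpha)$, where
$$u(\alpha+2\pi\omega)-2u(\alpha)+u(\alpha-2\pi\omega)=f(\alpha+u(\alpha)).\tag{1.1}$$
There is one formal solution $u=\sum_{n\ge1}u^{(n)}(\alpha)\varepsilon^n$ with zero average, the Lindstedt series. Its radius of convergence
$$\inf_{\alpha\in\mathbb R}\Big(\limsup_{n\to\infty}|u^{(n)}(\alpha)|^{1/n}\Big)^{-1}$$
is denoted by $\rho(\omega)$ for the standard map and by $\rho_0(\omega)$ for the semistandard map.

The Bryuno function is obtained by iterating
$$B(\omega)=-\log\omega+\omega B(1/\omega)\quad(0<\omega<1),\qquad B(\omega+1)=B(\omega).\tag{1.2}$$
An irrational $\omega$ is a *Bryuno number* if $B(\omega)<\infty$. On the rationals the same recursion, stopped by the value $0$ at the integers, defines a finite quantity $B_*(p/q)$. Yoccoz's nearest-integer version of $B$ differs from ours by a $1/2$-Hölder function [MMY, Theorem 4.6]. Our results hold for it too, once twice that difference is added to $\Upsilon$.

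Davie [D] for the semistandard map, and Berretti and Gentile [BG2] for the standard map, proved that
$$|\log\rho_0+2B|\le C,\qquad|\log\rho+2B|\le C.\tag{1.3}$$
To state our refinement, let $d_j=4\sin^2\pi j\omega$ and define $\psi_n(\omega)$ by
$$\psi_1=1,\qquad(n-1)\psi_n=\sum_{j=1}^{n-1}\frac{j}{d_j}\,\psi_j\psi_{n-j}.\tag{1.4}$$
For an irreducible fraction $p/q$ the number $A_{p/q}=\psi_q(p/q)$ is finite and positive. Let $p_k/q_k$ be the convergents of $\omega$, and put
$$\mathcal E(q)=\frac{\log^2(2q)}{q}.$$

**Theorem 1.** *There is a continuous function $\Upsilon:\mathbb R/\mathbb Z\to\mathbb R$ with*
$$\Upsilon(p/q)=\log2+2B_*(p/q)+\frac1q\log\frac{8\pi^2}{q^3A_{p/q}},\tag{1.5}$$
*and there are constants $c,C>0$, such that the following holds for every Bryuno number $\omega$.*

(i) *One has $\log\rho_0(\omega)+2B(\omega)=\Upsilon(\omega)$, and $|\Upsilon(\omega)-\Upsilon(p_k/q_k)|\le C\mathcal E(q_k)$ for all $k$.*

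(ii) *For every $k$ with $q_k\le e^{cB(\omega)}$,*
$$0\le\Upsilon(\omega)-\log\rho(\omega)-2B(\omega)\le C\mathcal E(q_k).\tag{1.6}$$

The choice $k=0$ is always allowed and gives (1.3), which we do not assume. Along any sequence with $B(\omega)\to\infty$ and no rational accumulation point modulo $1$, (1.6) gives the asymptotic formula $\rho=(1+o(1))e^{\Upsilon-2B}$. The next result shows that (1.6) is sharp up to the logarithm. All limits are taken along Bryuno numbers.

**Theorem 2.** *Let $\Lambda=\log\rho+2B$.*

(i) *For every real $\omega_0$, $\limsup_{\omega\to\omega_0}\Lambda(\omega)=\Upsilon(\omega_0)$. If $\omega_0$ is irrational and not a Bryuno number, the limit exists.*

(ii) *At every rational,*
$$\Upsilon(p/q)-C\mathcal E(q)\le\liminf_{\omega\to p/q}\Lambda(\omega)\le\Upsilon(p/q)-\frac{\log4}{q}.$$

(iii) *Every interval contains a set of positive measure of Bryuno numbers at which $\Lambda$ is discontinuous.*

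The question whether such error functions are continuous goes back to [M, MS, MMY]. For quadratic Siegel disks continuity was proved by Buff and Chéritat [BC], whose formula at the rationals is the model for (1.5). Hölder continuity on numbers of high type is due to Cheraghi and Chéritat [CC]. The bounds (1.3) were extended to other maps in [G, CM], and [CM] records that continuity was open beyond the quadratic polynomial. Our theorems answer the question affirmatively for $\rho_0$ and negatively for $\rho$.

We do not use the resummation of trees of [BG2]. We combine the positivity of (1.4), exploited in [GP, D], with a KAM iteration whose loss of analyticity is twice the tail of the Bryuno sum, up to a small error. That iteration uses the slow convergence of Rüssmann and Pöschel [R, P], and starts from an approximate solution and an adapted frame as in [LGJV]. The pendulum limits at resonances were found in [BM, BG1, BMS]; we derive them in the form we need.

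Section 2 introduces the formalism, states the main estimate and deduces (1.6) from it. Sections 3 and 4 treat the limit at resonances and complete the proofs of the theorems. The two technical lemmata are proved in Sections 5 and 6.

## 2. Formalism: convergents, coefficients and the main estimate

The letter $C$ denotes absolute constants unless stated otherwise, and $\|x\|$ is the distance from $x$ to $\mathbb Z$. Put $\beta_j=|q_j\omega-p_j|$, $\beta_{-1}=1$ and $q_{-1}=0$. We use the classical facts
$$\frac1{2q_{j+1}}<\beta_j<\frac1{q_{j+1}},\qquad q_j\beta_{j-1}+q_{j-1}\beta_j=1,\qquad\|\nu\omega\|\ge\beta_j\quad(0<\nu<q_{j+1}).\tag{2.1}$$
Since $q_{j+2}\ge2q_j$, we have $\sum_{j\ge k}\mathcal E(q_j)\le C\mathcal E(q_k)$, and likewise with $\log$ in place of $\log^2$.

When $k$ is fixed we write $q=q_k$ and $Q=2q$. We denote by $I_k$ the closure of the set of irrationals with the same partial quotients as $\omega$ up to index $k$. It is an interval of length at most $q^{-2}$, with $p_k/q_k$ as an endpoint. Set
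$$B_k=\sum_{j<k}\beta_{j-1}\log\frac{\beta_{j-1}}{\beta_j},\qquad T_k=\sum_{j\ge k}\frac{\log q_{j+1}}{q_j}.$$
Then $B_k\to B$, and $B_k$ extends continuously to $I_k$ with the value $B_*(p_k/q_k)$ at $p_k/q_k$.

For a function $g$ of the angle, let $g_\pm$ be its translates by $\pm2\pi\omega$, and let $Dg=2g-g_+-g_-$. Put
$$t=-\varepsilon/2,\qquad z=te^{i\alpha},\qquad w=te^{-i\alpha},\qquad\Phi=iu.$$
For the standard map, (1.1) becomes
$$D\Phi=ze^{\Phi}-we^{-\Phi},\qquad\Phi=\sum\Phi_{ij}z^iw^j,\qquad\Phi(w,z)=-\Phi(z,w).\tag{2.2}$$
Here $D$ multiplies $z^iw^j$ by $d_{i-j}$.

The semistandard map corresponds to $\phi(z)=\Phi(z,0)$. The series $\psi=ze^{\phi}=D\phi$ has the coefficients (1.4). Since $\psi_n/4\le\phi_n\le\psi_{n+1}$, both $\phi$ and $\psi$ have radius of convergence $r=\rho_0/2$. Let $R$ be the radius of the largest bidisc $\{|z|,|w|<R\}$ on which $\Phi$ converges. Finally, put
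$$c_n=\log(\psi_n/8),\qquad L_n=\max_{j\le n}c_j/j.$$

**Lemma 1.** *$\rho=2R\le\rho_0$.*

**Lemma 2.** *One has $B=B_k+T_k+O(q^{-1}\log Q)$. The oscillations on $I_k$ of $B_k$, and of $c_n/n$ for $n\le q$, are $O(q^{-1}\log Q)$.*

**Lemma 3.** *The sequence $c_n$ is superadditive, so $L_n$ increases to $-\log r$. Moreover*
$$\psi_{mn}\ge m\psi_n\,(\psi_n/4d_n)^{m-1}\qquad(m,n\ge1).\tag{2.3}$$

*Proof of Lemma 1.* Clearly $\rho\ge2R$ and $R\le r$. We use the trigonometric Remez inequality [BE, §5.1]. It says that a real trigonometric polynomial of degree at most $n$, bounded by $1$ outside a subset of the circle of measure $\mu\le\pi/2$, is bounded everywhere by $e^{Cn\mu}$.

If $0<\varepsilon<\rho$, then $u^{(n)}\varepsilon^n\to0$ pointwise. By Egorov's theorem, for any $\mu>0$ and large $n$ we get $\max|u^{(n)}|\varepsilon^n\le e^{Cn\mu}$. The same bound holds for the Fourier coefficients, so $2R\ge\varepsilon$. ∎

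*Proof of Lemma 2.* By (2.1), $|\beta_{j-1}-1/q_j|\le\beta_j$. Hence the $j$-th term of $B$ differs from $q_j^{-1}\log q_{j+1}$ by
$$O\big(q_j^{-1}\log2q_j+q_{j+1}^{-1}\log2q_{j+1}\big),$$
which gives the first claim. For $j<k$, $\beta_j$ is affine on $I_k$ with slope $\pm q_j$. So the $j$-th term of $B_k$ has derivative $O(q_{j+1}\log Q)$, and $B_k'=O(q\log Q)$.

Induction on (1.4), whose terms are positive, gives
$$|\partial_\omega\log\psi_n|\le2\pi n\sum_{0<\nu<n}|\cot\pi\nu\omega|.$$
The points $\nu\omega$, $0\le\nu<q$, are $1/2q$-separated modulo $1$, so for $n\le q$ the sum is $O(q\log Q)$. It remains to multiply by $|I_k|\le q^{-2}$. ∎

*Proof of Lemma 3.* For $j\ge i$, keeping one term of (1.4) and using $d_j\le4$ gives $\psi_{i+j}\ge\psi_i\psi_j/8$. This is superadditivity, and Fekete's lemma gives the limit.

To prove (2.3), let $\xi=\psi_n/4d_n$. Keep only the multiples of $n$ in (1.4) and use $d_{jn}\le j^2d_n$. By induction on $m\ge2$,
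$$m\psi_{mn}\ge4\psi_n\xi^{m-1}\sum_{j=1}^{m-1}(m-j)=2m(m-1)\psi_n\xi^{m-1}\ge m^2\psi_n\xi^{m-1}.\qquad∎$$

The main estimate says that finitely many coefficients of the semistandard map bound both radii from below. It is proved in Section 5.

**Lemma 4.** *There is $C_1$ such that, for every Bryuno number $\omega$, every $k\ge0$ and $1\le n\le q=q_k$,*
$$\log r\ge-L_n-2T_k-C_1n^{-1}\log Q,\tag{2.4}$$
$$\log R\ge\min\{-L_q-2T_k-C_1q^{-1}\log Q,\ -C_1\log Q\}.\tag{2.5}$$

Positivity now provides the matching upper bound on $r$.

**Lemma 5.** *With the same notation,*
$$0\le L_q-L_n\le Cn^{-1}\log Q,\qquad|\log r+L_q+2T_k|\le C\mathcal E(q).\tag{2.6}$$

*Proof.* Let $\omega'\in I_k$ have all its later partial quotients equal to $1$. Then $T_k(\omega')=O(q^{-1}\log Q)$. By Lemma 3 and (2.4), at $\omega'$ we have
$$L_q\le-\log r\le L_n+Cn^{-1}\log Q.$$
Lemma 2 transfers the inequality between $L_q$ and $L_n$ to $\omega$.

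Given $n\le q$, choose $j\le n$ with $c_j/j=L_n$, and let $n'=j\lfloor n/j\rfloor>n/2$. Superadditivity gives $c_{n'}\ge n'L_n\ge n'L_q-C\log Q$. Start from $n=q$, replace $n$ by $n-n'$, and repeat. This writes $q$ as a sum of at most $\log_2Q$ such integers $n'$. Therefore
$$c_q\ge qL_q-C\log^2Q.\tag{2.7}$$

Let $q'=q_{k+1}$. If $q'>q$, then $4/q'^2\le d_q\le4\pi^2/q'^2$. Apply (2.3) with $n=q$ and $m=\lfloor q'/q\rfloor\ge q'/2q$, and then (2.7). We obtain
$$L_{q'}\ge\frac1q\log\frac{\psi_q}{4d_q}+\frac1{mq}\log\frac{d_q}2\ge L_q+\frac{2\log q'}q-C\mathcal E(q)-C\mathcal E(q').$$
The inequality between the outer terms is trivial when $q'=q=1$. Summing over the indices from $k$ on gives $-\log r\ge L_q+2T_k-C\mathcal E(q)$. The opposite bound is (2.4). ∎

Lemmata 2 and 5 give the formula
$$\log\rho_0+2B=\log2-L_{q_k}+2B_k+O(\mathcal E(q_k)).\tag{2.8}$$
Taking $k=0$ shows that the left side is bounded. We call it $\Upsilon(\omega)$.

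*Proof of Theorem 1(ii).* The middle term of (1.6) is $\log(r/R)$, which is nonnegative. By (2.5) and (2.6),
$$\log(r/R)\le\max\{C\mathcal E(q),\ \log r+C_1\log Q\}.$$
We know that $\log r\le C-2B$. If $B\ge(C_1+1)\log q$, the second entry is thus at most $C-\log q$. This is bounded above by a constant times $\mathcal E(q)$. ∎

## 3. Limit at resonances: the semistandard map

Fix $p/q$, put $A=A_{p/q}$, and let $\omega=p/q+\delta$. In this section and the next, constants may depend on $p/q$. For small $\delta$ of a given sign, $p/q=p_k/q_k$ with a fixed $k$, and $q_{k+1}$ is comparable to $1/|\delta|$. Define
$$r_\delta=(8\pi^2q\,\delta^2/A)^{1/q}.$$

**Lemma 6.** *As $\delta\to0$, $L_{q_{k+1}}(\omega)=-\log r_\delta+o(1)$.*

*Proof.* Let $n=\lfloor|\delta|^{-1/2}\rfloor$. By (2.6) at index $k+1$, it is enough to treat $L_n$. Set $d^*_\nu=(2\pi\nu\delta)^2$ if $q\mid\nu$, and $d_\nu^*=d_\nu(p/q)$ otherwise. Then $d_\nu/d_\nu^*\to1$ uniformly for $\nu\le n$. Each $\psi_j$ is a homogeneous polynomial of degree $j-1$ in the $1/d_\nu$, with positive coefficients. So $L_n=L_n^*+o(1)$, where the star marks quantities built from the $d_\nu^*$.

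Let $\psi^0$ be the series obtained on replacing $1/d_\nu^*$ by $0$ for $q\mid\nu$. It does not depend on $\delta$. It converges near $0$, because its divisors are bounded below. Write its part in powers of $z^q$ as $Az^qv(z^q)$. Then $v$ has nonnegative coefficients and $v(0)=1$.

Let $y$ be the part of $\phi^*$ in powers of $z^q$. The substitution $z\mapsto ze^{y(z)}$ preserves the class of each exponent modulo $q$, and for $q\nmid\nu$ the divisor $d^*_\nu$ depends only on that class. Hence $\psi^*(z)=\psi^0(ze^{y(z)})$. In the variables $\zeta=(z/r_\delta)^q$ and $Y=qy$, the equation for $y$ reads
$$(\zeta\partial_\zeta)^2Y=2\zeta e^Y\,v(r_\delta^q\zeta e^Y).\tag{3.1}$$

With $v$ replaced by $1$, the solution is $-2\log(1-\zeta)$. Therefore the coefficients of $Y$ satisfy $Y_m\ge2/m$, and $\psi^*_{mq}\ge\delta^2r_\delta^{-mq}$. Taking $m=\lfloor n/q\rfloor$ gives $L_n^*\ge-\log r_\delta-o(1)$.

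Conversely, fix $0<\zeta_0<1$ and $\kappa>1$ with $\kappa\zeta_0<1$. The function $\bar Y=-2\log(1-\kappa\zeta)$ solves (3.1) with $v$ replaced by $\kappa$. For small $\delta$ we have $v(r_\delta^q\zeta_0e^{\bar Y(\zeta_0)})\le\kappa$. Iterate, starting from $0$, the monotone map
$$Y\mapsto\int_0^\zeta\log(\zeta/\xi)\,2e^{Y(\xi)}v\big(r_\delta^q\xi e^{Y(\xi)}\big)\,d\xi.$$
The iterates stay below $\bar Y$ on $[0,\zeta_0]$, and their coefficients increase to those of $Y$. So $Y(\zeta_0)\le\bar Y(\zeta_0)$, and $\psi^*(\zeta_0^{1/q}r_\delta)\le1$ for small $\delta$. This gives $L_n^*\le-\log(\zeta_0^{1/q}r_\delta)$, and $\zeta_0$ is arbitrarily close to $1$. ∎

*Proof of Theorem 1(i).* By (2.8) and Lemma 2, the oscillation of $\Upsilon$ on the Bryuno numbers of $I_k$ is at most $C\mathcal E(q_k)$, with $C$ absolute. So $\Upsilon$ has a limit at every irrational point, equal to its value if the point is a Bryuno number.

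As $\omega\to p/q$ from either side, $\beta_k=q|\delta|$ and $\beta_{k-1}=1/q+O(\delta)$. Hence
$$B_{k+1}(\omega)=B_*(p/q)-q^{-1}\log(q^2|\delta|)+o(1).$$
Insert this and Lemma 6 into (2.8) at index $k+1$. The terms in $\log|\delta|$ cancel, and the limit is (1.5).

Thus $\Upsilon$ has a limit at every real point, and so extends continuously. The bound on its oscillation extends to all of $I_k$, which contains $p_k/q_k$. ∎

## 4. Limit at resonances: the standard map

Let $Y(\zeta,\zeta')=\sum Y_{ij}\zeta^i\zeta'^j$ be the antisymmetric formal solution of the pendulum equation
$$(\zeta\partial_\zeta-\zeta'\partial_{\zeta'})^2Y=2(\zeta e^Y-\zeta'e^{-Y}).\tag{4.1}$$
The first of the next three lemmata is the formal part of the result of [BG1].

**Lemma 7.** *As $\delta\to0$, $\Phi(r_\delta z,r_\delta w)\to q^{-1}Y(z^q,w^q)$ coefficient by coefficient.*

**Lemma 8.** *The series $Y$ converges on no bidisc of radius greater than $1/4$.*

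**Lemma 9.** *If $0<s<R$ and $n=i+j$, then $|\Phi_{ij}|\le Cn^2s^{-n}\log(2+1/s)$.*

*Proof of Lemma 7.* Call $z^iw^j$ resonant if $q\mid i-j$, and let $\partial=z\partial_z-w\partial_w$. Define a nonresonant series $\chi(z,w;\varpi)$ and a resonant series $V(z,w;\varpi)$ by
$$D_{p/q+\varpi}\,\chi=ze^{\chi}-we^{-\chi}-V,$$
where the subscript indicates the rotation number. Their coefficients are analytic at $\varpi=0$. Both series are antisymmetric, so $V$ has no terms with $i=j$. Thus $V$ starts in degree $q$, with a term that equals $A(z^q-w^q)$ at $\varpi=0$.

Let $y$ be the resonant part of $\Phi$. Put $Z=ze^y$, $W=we^{-y}$ and $\varpi=\delta(1+\partial y)$, and define the nonresonant series $\varrho$ by
$$\Phi=y+\chi(Z,W;\varpi)+\delta^2\varrho.$$
Call a series *regular* if each of its coefficients is a polynomial in the coefficients of $y$ and $\varrho$ of no higher degree, analytic in $\delta$ at $0$. Write $O(\delta^2)$ for $\delta^2$ times a regular series. Since $y_\pm=e^{\pm2\pi i\delta\partial}y$, we have $\varpi_\pm=\varpi+O(\delta^2)$ and
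$$Z_\pm=e^{\pm2\pi i(p/q+\varpi)}Z\,(1+O(\delta^2)),\qquad W_\pm=e^{\mp2\pi i(p/q+\varpi)}W\,(1+O(\delta^2)).$$
Substituting in (2.2) and using the equation for $\chi$, we get
$$\delta^{-2}Dy+D\varrho=\delta^{-2}V(Z,W;\varpi)+z\mathcal N_1+w\mathcal N_2,\tag{4.2}$$
with $\mathcal N_1,\mathcal N_2$ regular.

Now rescale $z$ and $w$ by $r_\delta$. On resonant monomials $\delta^{-2}D\to4\pi^2\partial^2$. On nonresonant ones $D$ has an invertible limit. The last two terms of (4.2) acquire a factor $r_\delta$, and $\delta^{-2}r_\delta^q=8\pi^2q/A$.

By induction on the degree, the rescaled $\varrho$ tends to $0$, and the rescaled $y$ tends to the antisymmetric solution of
$$\partial^2y=2q(z^qe^{qy}-w^qe^{-qy}).$$
That solution is $q^{-1}Y(z^q,w^q)$. The rescaled term $\chi(Z,W;\varpi)$ tends to $0$. ∎

*Proof of Lemma 8.* Suppose that $Y$ converges on a bidisc of radius $t_0>1/4$. The function $x(\alpha)=\alpha-iY(te^{i\alpha},te^{-i\alpha})$ solves $x''=-4t\sin x$. So $E(t)=x'^2-8t\cos x$ does not depend on $\alpha$. It is holomorphic for $|t|<t_0$, with $E(0)=1$.

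For small $t$, Gauss's formula for the arithmetic-geometric mean gives
$$1=\frac1{2\pi}\int_0^{2\pi}\frac{dx}{\sqrt{E+8t\cos x}}=\frac1{\operatorname{agm}(\sqrt{E+8t},\sqrt{E-8t})}.$$
This equation determines $E$ uniquely near $1$. Let $\mu(\beta)=\operatorname{agm}(1,\cos\beta)$. Since $\operatorname{agm}(e^{i\beta},e^{-i\beta})=\mu(\beta)$, for small real $\beta$ we obtain
$$E\Big(\frac{i\sin2\beta}{8\mu(\beta)^2}\Big)=\frac{\cos2\beta}{\mu(\beta)^2}.$$
As $\mu^2\ge\cos\beta$, the argument of $E$ has modulus at most $1/4$ for all $0\le\beta<\pi/2$. By analyticity the identity holds on that whole interval. When $\beta\to\pi/2$ the left side stays bounded, while the right side tends to $-\infty$. This is a contradiction. ∎

*Proof of Lemma 9.* Let $\mathcal M(\sigma)$ be the maximum of $|\Phi|$ on the closed bidisc of radius $\sigma$. On the torus $|z|=|w|=\sigma$, (2.2) gives
$$\sigma\,(e^{|\operatorname{Re}\Phi|}-1)\le4\mathcal M(\sigma).$$
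(The semistandard version of this inequality appears in [T].) The Borel–Carathéodory inequality on complex lines through $0$ then yields
$$\mathcal M(\sigma')\le\frac{2\sigma'}{\sigma-\sigma'}\log\Big(1+\frac{4\mathcal M(\sigma)}\sigma\Big)\qquad(\sigma'<\sigma).$$
Let $\mathcal A=\max_{0\le\xi\le1}\xi^2\mathcal M((1-\xi)s)$. At a maximizing $\xi$, take $\sigma'=(1-\xi)s$ and $\sigma=(1-\xi/2)s$. Then
$$\mathcal A\le4\xi\log\Big(1+\frac{32\mathcal A}{\xi^2s}\Big)\le C+4\log(1+\mathcal A/s).$$
So $\mathcal A\le C\log(2+1/s)$. Cauchy's estimate at radius $ns/(n+1)$ gives the claim. ∎

*Proof of Theorem 2.* When $\omega\to p/q$, the fraction $p/q$ is eventually a convergent of $\omega$, and $B(\omega)\to\infty$. Theorem 1 then gives the lower bound in (ii). Since $\Lambda\le\Upsilon$, approximating $\omega_0$ by rationals with large denominators gives the first claim of (i). If $\omega_0$ is irrational and $B(\omega_0)=\infty$, then $B(\omega)\to\infty$ as $\omega\to\omega_0$, because each $B_k$ is continuous at $\omega_0$. So (1.6) eventually applies with any fixed $k$, and (i) follows.

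We turn to the upper bound in (ii). Fix $1<\kappa<\kappa'<4$. By Lemma 8 there are infinitely many $(i,j)$ with $|Y_{ij}|\ge\kappa'^{\,i+j}$. For such a pair let $n=q(i+j)$ and
$$g(\delta)=r_\delta^n\,\Phi_{qi,qj}(p/q+\delta).$$
This function is meromorphic in $\delta$, and its only possible pole in $|\delta|\le1/4qn$ is at $0$. By Lemma 7 it is regular there, with $g(0)=Y_{ij}/q$.

On the circle $|\delta|=1/4qn$ we have $|d_\nu|\ge(qn)^{-2}$ for $1\le\nu\le n$. The majorant equation $\mathcal T=(qn)^2(z+w)e^{\mathcal T}$ gives $|g|\le(Cn)^{2n}$ on that circle. By the Schwarz lemma, $|g(\delta)-g(0)|\le(Cn)^{2n+1}|\delta|$. Hence, for large $n$,
$$|g(\delta)|\ge\kappa'^{\,n/q}/2q\qquad\text{when}\quad e^{-2n^2}<|\delta|<e^{-n^2}.\tag{4.3}$$

Suppose that $R(\omega)>\kappa^{-1/q}r_\delta$ for some $\delta$ in this window. Lemma 9 would give $|g(\delta)|\le Cn^4\kappa^{n/q}$, which contradicts (4.3) for large $n$. So $R\le\kappa^{-1/q}r_\delta$ throughout the window.

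On the other hand, (2.6) and Lemma 6 give $\log r=\log r_\delta-2T_{k+1}+o(1)$. In these windows, therefore,
$$\Upsilon(\omega)-\Lambda(\omega)\ge q^{-1}\log\kappa-2T_{k+1}(\omega)-o(1).$$
Choose the partial quotient of index $k+1$ so that $I_{k+1}$ lies in the window. Require the partial quotient of index $k+1+l$ to be at most $2^l$ for every $l\ge1$. These conditions define a set of positive measure, on which $T_{k+1}=o(1)$ uniformly. Letting $\kappa\to4$ proves (ii).

For large $n$ we have $\Lambda<\Upsilon$ on this set, so by (i) $\Lambda$ is discontinuous at each of its points. This proves (iii). ∎

## 5. Proof of Lemma 4

Let $\mathbb S_h=\{x\in\mathbb C/2\pi\mathbb Z:|\operatorname{Im}x|<h\}$. Let $f$ be entire and $2\pi$-periodic, with zero average. Given holomorphic functions $U,J$ on $\mathbb S_h$, put $X=x+U$ and
$$\begin{aligned}
e_1&=X_+-2X+X_--f(X),\\
e_2&=J_+-2J+J_-+X'_+-X'_--f'(X)J,\\
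e_3&=X'X'_++X'J_+-X'_+J-1.
\end{aligned}$$
The following KAM statement is proved in Section 6.

**Lemma 10.** *For every $m$ there is $M$ with the following property. Let $\omega$ be a Bryuno number, $q=q_k$, $Q=2q$ and $h\ge2T_k+M/q$. Suppose that*

- *$|U|,|J|\le Q^m$ on $\mathbb S_h$;*
- *$|f|\le Q^m$ within distance $1$ of $X(\mathbb S_h)$;*
- *$|e_1|,|e_2|,|e_3|\le Q^{-M}$ on $\mathbb S_h$.*

*Then (1.1) has a holomorphic solution $u$ on $\mathbb S_{2/q}$ with $|u-U|\le1/q$. If the data depend holomorphically on a parameter, so does $u$.*

We construct $U$ and $J$ from the first $n$ coefficients of $\psi$. The constants $C$ below do not depend on the number $M'$, which is chosen at the end.

**[1] A second solution of the linearized equation.** The series $H=1+z\phi'$ satisfies $z\psi'=H\psi$ and $DH=\psi H$. Define $H^\theta=\sum H_j^\theta z^j$ by
$$H_0^\theta=1,\qquad4\sin^2\pi(\theta+j\omega)\,H_j^\theta=\sum_{i=1}^j\psi_iH^\theta_{j-i}.$$
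Then $H^0=H$, and
$$2H^\theta-e^{2\pi i\theta}H_+^\theta-e^{-2\pi i\theta}H_-^\theta-\psi H^\theta=4\sin^2\pi\theta.$$
Put $\Xi=(2\pi i)^{-1}\partial_\theta H^\theta|_{\theta=0}$. We claim that
$$(D-\psi)\Xi=H_+-H_-,\qquad HH_++H\Xi_+-H_+\Xi=1.\tag{5.1}$$
The first identity follows by differentiation. Together with $DH=\psi H$, it shows that the left side of the second is invariant under translation by $2\pi\omega$. That side therefore equals its constant term, which is $1$.

Each $H_j^\theta$ is a positive combination of products of factors $\sin^{-2}\pi(\theta+\nu\omega)$ with distinct $\nu\le j$. Hence
$$|\Xi_j|\le H_j\sum_{\nu=1}^j|\cot\pi\nu\omega|\le q^2H_j\qquad(j<q).\tag{5.2}$$

**[2] Truncation.** Let $s_0=e^{-L_n}$, so that $\psi_js_0^j\le8$ for $j\le n$. For $j<q$ we have $d_j\ge4/q^2$. The majorant equation $\mathcal T=ze^{q^2\mathcal T/4}$ then gives $\psi_j\le q^{2(j-1)}$ for $j\le q$. Thus $q^{-2}\le s_0\le8$.

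Let $\bar\phi,\bar H,\bar\Xi$ consist of the terms of degree less than $n$ of $\phi,H,\Xi$. Let $\bar\psi$ consist of the terms of degree at most $n$ of $\psi$. By (5.2), these polynomials are bounded by $Q^C$ on $|z|\le s_0$. Put
$$s=s_0\,Q^{-M'/n}.$$
The truncated series satisfy $D\phi=\psi$ and (5.1) up to errors that vanish to order $n$ at $0$. By the Schwarz lemma these errors are at most $Q^{C-M'}$ on $|z|\le s$.

We must also compare $ze^{\bar\phi}$ with $\bar\psi$. The polynomial $\mathcal R=\bar H\bar\psi-z\bar\psi'$ has nonnegative coefficients and vanishes to order $n+1$. For $0<\xi\le s$,
$$0\le-\frac d{d\xi}\frac{\bar\psi(\xi)}{\xi e^{\bar\phi(\xi)}}=\frac{\mathcal R(\xi)}{\xi^2e^{\bar\phi(\xi)}}\le Q^C\xi^{n-1}s_0^{-n-1}.$$
Integration gives $0\le1-\bar\psi(s)/(se^{\bar\phi(s)})\le Q^{C-M'}$. For large $M'$ it follows that
$$e^{\bar\phi(s)}\le2\bar\psi(s)/s\le2\bar\psi(s_0)/s_0\le Q^C.$$
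The series $ze^{\bar\phi}-\bar\psi$ has nonnegative coefficients. Therefore
$$|e^{\pm\bar\phi(z)}|\le Q^C,\qquad|ze^{\bar\phi(z)}-\bar\psi(z)|\le Q^{C-M'}\qquad(|z|\le s).\tag{5.3}$$

**[3] The semistandard map.** Take $|t|<t_0<s$, $h=\log(s/t_0)$ and $z=te^{ix}$. Set $U=-i\bar\phi(z)$ and $J=\bar\Xi(z)$. Then
$$X'=\bar H,\qquad f(X)=ize^{\bar\phi},\qquad f'(X)=-ze^{\bar\phi}.$$
By [2], the size hypotheses of Lemma 10 hold with an absolute $m$, and $|e_i|\le Q^{C-M'}$.

**[4] The standard map.** With the same $h$, and $w=te^{-ix}$, set
$$U=-i\big(\bar\phi(z)-\bar\phi(w)\big),\qquad J=\bar\Xi(z)-\bar\Xi(w).$$
Assume in addition that $t_0\le Q^{-M'}$. The size hypotheses hold again, by (5.3).

Where $\operatorname{Im}x\le0$ we have $|w|\le t_0$. There $w$, $\bar\phi(w)$, $w\bar\phi'(w)$, $\bar\Xi(w)$ and their translates are at most $Q^{C-M'}$. So the errors $e_i$ differ from those of [3] by at most $Q^{C-M'}$.

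Since $U$, $J$ and $f$ are odd, $e_1$ and $e_2$ are odd, and $e_3(-x)=e_3(x-2\pi\omega)$. The same bounds therefore hold where $\operatorname{Im}x\ge0$.

**[5] Conclusion.** Fix $M'$ so that $Q^{C-M'}\le Q^{-M}$. Lemma 10 applies with $t_0=se^{-2T_k-M/q}$ in case [3], and with the minimum of this number and $Q^{-M'}$ in case [4]. It gives a solution $u$ that is holomorphic for $|t|<t_0$.

Because $U$ has zero average, the average $\bar u$ of $u$ satisfies $|\bar u|\le1/q$. So $u(\alpha-\bar u)-\bar u$ is a solution with zero average on $\mathbb S_{1/q}$, holomorphic in $t$. By formal uniqueness, its Taylor series is the Lindstedt series. This proves (2.4) and, with $n=q$, (2.5). ∎

## 6. Proof of Lemma 10

Write $\langle g\rangle$ for the average of $g$, and $\nabla g=g_+-g$. We use the Fourier norm $\|g\|_h=\sum|g_\nu|e^{h|\nu|}$. For $0<\sigma\le1$ it satisfies
$$\|g\|_{h-\sigma}\le3\sigma^{-1}\sup_{\mathbb S_h}|g|.\tag{6.1}$$
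Let $\mathcal D(h,\eta)=\mathbb S_h\times\{|y|<\eta\}$. A holomorphic map $G=(G_1,G_2)$ on this domain, of degree one in $x$, is *exact* if $G^*(y\,dx)-y\,dx$ is an exact form. To such a map we associate functions $a,b,\tau$ by
$$G(x,0)=(x+2\pi\omega+a(x),\ b(x)),\qquad\tau(x)=\partial_yG_1(x,0).$$

**Lemma 11.** *There is $P_0\ge100$ with the following property. Let $K\ge1$ be an integer and $\Omega\ge1$, with $|e^{2\pi i\nu\omega}-1|\ge1/\Omega$ for $0<|\nu|<K$. Let $P\ge\max\{P_0,K\}$, $h>1/K$ and $0<\vartheta<\eta\le P^{-3}$. Put*
$$\mathsf a=\vartheta^6/\Omega,\qquad\mathsf b=\vartheta^8/\Omega^2.$$
*Let $G$ be exact on $\mathcal D(h,\eta)$, with first and second derivatives bounded by $P$, and*
$$\|a\|_h\le\mathsf a,\qquad\|b\|_h\le\mathsf b,\qquad\|\tau-1\|_h\le1/10.$$
*Then there are a map $\Psi:\mathcal D(h-1/K,\eta-\vartheta)\to\mathcal D(h,\eta)$ and an exact map $\tilde G$ on the smaller domain, with $G\Psi=\Psi\tilde G$. On that domain $\Psi-\mathrm{id}$ with its first derivatives, and $\tilde G-G$ with its first and second derivatives, are bounded by $\vartheta$. Moreover*
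$$\|\tilde a\|_{h-1/K}\le e^{-3/4}\mathsf a,\qquad\|\tilde b\|_{h-1/K}\le e^{-1}\|b\|_h+\vartheta\mathsf b,\qquad\|\tilde\tau-\tau\|_{h-1/K}\le\vartheta.$$

*Proof.* Let $\Pi$ be the projection on the modes $0<|\nu|<K$. Define trigonometric polynomials $v,\xi$ of degree less than $K$ by
$$\nabla v=\Pi b,\qquad\langle a+\tau v\rangle=0,\qquad\nabla\xi=\Pi(a+\tau v),\qquad\langle\xi\rangle=0.$$
Since $\|v-\langle v\rangle\|_h\le\Omega\mathsf b=\vartheta^2\mathsf a$, we get $\|v\|_h\le1.2\,\mathsf a$ and $\|\xi\|_h\le3\vartheta^6$. Set
$$\Psi(x,y)=\Big(x+\xi(x),\ v(x)+\frac y{1+\xi'(x)}\Big).$$

The degrees of $v$ and $\xi$ are less than $K$. So on $\mathcal D(h+3/K,1)$ we have $\Psi-\mathrm{id}=O(P\vartheta^6)$, with first derivatives $O(P^2\vartheta^6)$. In particular $\Psi^{-1}$ is defined on $\mathcal D(h+2/K,1/2)$, which contains the image of $G$.

Also, $\Psi$ maps $\mathcal D(h-1/2K,\eta-\vartheta/2)$ into $\mathcal D(h-1/4K,\eta)$. On the former domain $\tilde G=\Psi^{-1}G\Psi$ is defined, and $\tilde G-G=O(P^2\vartheta^6)$. Cauchy's estimates and (6.1) give the asserted bounds on $\tilde G-G$ and $\tilde\tau-\tau$.

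The form $\Psi^*(y\,dx)-y\,dx$ is closed, and a map of degree one changes a closed form by an exact one. So $\tilde G$ is exact.

Exactness of $G$ has two consequences. First, $\langle b(1+a')\rangle=0$, so $\langle b\rangle=O(P\mathsf a\mathsf b)$. Second, $\det DG=1$, so $\partial_yG_2(x,0)=1+O(P\mathsf a)$ on $\mathbb S_{h-1/4K}$.

Now expand the identity $\Psi(\tilde G(x,0))=G(x+\xi,v)$ for $x\in\mathbb S_{h-1/2K}$. Write $x_+=x+2\pi\omega$. The first component is
$$\tilde a+\xi(x_++\tilde a)=\xi+a(x+\xi)+\tau(x+\xi)v+O(P\mathsf a^2).$$
It gives $\tilde a=a+\tau v-\nabla\xi+O(P\vartheta^6\mathsf a)$, and in particular $\tilde a=O(\mathsf a)$. The second component is
$$v(x_++\tilde a)+\frac{\tilde b}{1+\xi'(x_++\tilde a)}=b(x+\xi)+v+O(P\mathsf a^2).$$
Since $\mathsf a^2=\vartheta^4\mathsf b$, it gives $\tilde b=b-\langle b\rangle-\nabla v+O(P\vartheta^4\mathsf b)$.

The main terms of $\tilde a$ and $\tilde b$ are the parts with $|\nu|\ge K$ of $a+(\tau-1)v$ and of $b$. Their norms at $h-1/K$ are at most $1.12\,e^{-1}\mathsf a$ and $e^{-1}\|b\|_h$. By (6.1) the remainders have norms $O(P^2\vartheta^6\mathsf a)$ and $O(P^2\vartheta^4\mathsf b)$. As $1.12\,e^{-1}<e^{-3/4}$ and $\vartheta\le P^{-3}$, the lemma follows for large $P_0$. ∎

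We now prove Lemma 10. The exponents $m_1,m_2$ below depend only on $m$.

**[1] Normal form.** The map
$$F(x_0,x_1)=(x_1,\ 2x_1-x_0+f(x_1))$$
changes the form $(x_1-x_0)\,dx_1$ by an exact form on $\mathbb C^2/(2\pi,2\pi)\mathbb Z$. Put $\Gamma=(X_-,X)$ and $N=(J_--X'_-,J)$. Then
$$F\circ\Gamma=\Gamma_+-(0,e_1),\qquad DF(\Gamma)N=\Gamma'_++N_+-(0,e_2),\qquad\det(\Gamma',N)=1+(e_3)_-.\tag{6.2}$$
Define $\Theta(x,y)=\Gamma(x)+\hat yN(x)$, where $\hat y$ is the small root of
$$\hat y\det(\Gamma',N)+\tfrac12\hat y^2\det(N',N)=y.$$
The Jacobian of $\Theta$ is identically $1$. By Cauchy's estimates, its derivatives of orders one to three are bounded by $Q^{m_1}$ on $\mathcal D(h-1/q,Q^{-m_1})$.

For $x\in\mathbb S_{h-2/q}$, the inverse function theorem gives a local inverse of $\Theta$ that sends $\Gamma(x_+)$ to $(x_+,0)$. It is defined on a ball whose radius is a negative power of $Q$, with exponent depending only on $m$. Use this branch to define $G=\Theta^{-1}F\Theta$.

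Thus there is $m_2\ge m_1+2$, with $2^{m_2}\ge P_0$, such that the following holds for large $M$. The map $G$ is holomorphic on $\mathcal D(h-2/q,Q^{-m_2})$, with first and second derivatives bounded by $Q^{m_2}-1$. By (6.2) and (6.1), with $h_0=h-3/q$,
$$\|a\|_{h_0},\ \|b\|_{h_0},\ \|\tau-1\|_{h_0}\le Q^{m_2-M}.$$
Finally, $\Theta^*((x_1-x_0)\,dx_1)-y\,dx$ is closed, so $G$ is exact.

**[2] Choice of the parameters.** For $K\ge q$, let $\Omega(K)$ be the least denominator $q_i\ge K$. By (2.1) it satisfies the nonresonance hypothesis of Lemma 11. Put $\lambda=8(3m_2+4)$ and
$$g(K)=\lambda\log2K+2\log\Omega(K).$$
For $j\ge0$ define
$$\mathsf b_j=e^{-g(q)-j},\qquad K_j=\max\{K:g(K)\le g(q)+j\},\qquad\Omega_j=\Omega(K_j),\qquad P_j=(2K_j)^{m_2},$$
$$\vartheta_j=(\mathsf b_j\Omega_j^2)^{1/8},\qquad\mathsf a_j=\mathsf b_j^{3/4}\Omega_j^{1/2},\qquad\eta_j=\sum_{i\ge j}\vartheta_i,\qquad h_{j+1}=h_j-1/K_j.$$

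We have $K_0=q$ and $\vartheta_j\le(2K_j)^{-\lambda/8}$. While $K_j$ stays constant, $\vartheta_j$ decreases by the factor $e^{-1/8}$ at each step. Hence
$$\eta_j\le9\sum_{K\ge K_j}(2K)^{-\lambda/8}\le P_j^{-3}.$$
Since $1/K_j$ is nonincreasing, comparison with an integral bounds the total loss of analyticity:
$$\sum_{j\ge0}\frac1{K_j}\le\frac1q+\sum_{K\ge q}\frac{g(K+1)-g(K)}K\le\frac{2\lambda+1}q+2T_k.\tag{6.3}$$
The last step uses that $\Omega$ jumps only after $K=q_i$, from $q_i$ to $q_{i+1}$. For $M\ge2\lambda+6$ we obtain $h_\infty=\lim h_j\ge2/q$.

**[3] Iteration.** Take $M$ so large that initially $\|a\|_{h_0}\le\mathsf a_0$, $\|b\|_{h_0}\le\mathsf b_0/2$ and $\|\tau-1\|_{h_0}\le1/20$. Lemma 11 then applies at every step, for three reasons:

- $\mathsf a_{j+1}\ge e^{-3/4}\mathsf a_j$;
- the ratio $\|b_j\|_{h_j}/\mathsf b_j$ grows by at most $e\vartheta_j$ at step $j$, and $e\eta_0<1/2$;
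- $\tau$ and the derivatives of $G$ change by at most $\eta_0<1/20$ in total.

Let $G^{(j)}$ and $\Psi_j$ be the resulting maps. The composition $\Psi^{(j)}=\Psi_0\circ\dots\circ\Psi_{j-1}$ has Lipschitz constant at most $\prod(1+2\vartheta_i)\le2$ on $\mathcal D(h_j,\eta_j)$. So $\Psi^{(j)}(x,0)$ converges uniformly on $\mathbb S_{h_\infty}$ to a map $\gamma$, with $|\gamma(x)-(x,0)|\le2\eta_0$.

For $x\in\mathbb S_{h_\infty}$ the point $G^{(j)}(x,0)$ lies in $\mathcal D(h_j,\eta_j)$, and it tends to $(x_+,0)$. Passing to the limit in $G\Psi^{(j)}(x,0)=\Psi^{(j)}G^{(j)}(x,0)$ gives $G\circ\gamma=\gamma_+$.

Hence $F\circ\Theta\circ\gamma=(\Theta\circ\gamma)_+$. The second component of $\Theta\circ\gamma$ is then $x+u(x)$, where $u$ solves (1.1) and $|u-U|\le4Q^{m_1}\eta_0\le1/q$. All the operations are holomorphic in the data and the convergence is uniform, which gives the last assertion. ∎

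## 7. Conclusions

The bounded quantity of [BG2] splits as
$$\log\rho+2B=\Upsilon-\log(\rho_0/\rho).$$
The first term is continuous and is determined by (1.5). The second measures the interaction of the two harmonics of $\sin x$. It is small when $B$ is large, unless $\omega$ is close to a rational with small denominator. This is why the continuity theorem of [BC] has an analogue for the semistandard map but not for the standard map.

The bound $C\mathcal E(q_k)$ on the oscillation of $\Upsilon$ on $I_k$ also gives pointwise regularity. Suppose that $\omega_0$ is Diophantine of every exponent greater than $2$, as almost every number is. Then for each $\sigma>0$, $q_{k+1}=O(q_k^{1+\sigma})$, and the distance from $\omega_0$ to the endpoints of $I_k$ is at least a constant times $q_k^{-2-\sigma}$. Consequently
$$|\Upsilon(\omega)-\Upsilon(\omega_0)|=O(|\omega-\omega_0|^{\gamma})\qquad\text{for every }\gamma<1/2.$$

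Several questions remain. We have not proved a uniform Hölder estimate for $\Upsilon$, nor found the exact lower limit in Theorem 2(ii). For a fixed rotation number with small $B$, such as the golden mean, (1.6) gives no better lower bound on $\rho$ than (1.3). Finally, our results concern the radius of convergence in complex $\varepsilon$. The corresponding conjecture for the real breakdown threshold, discussed in [MS, BG3], is not settled here.
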